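\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Tr}{\mathrm{Tr}}

\begin{document}
\title{Deformation rings and special cycles modulo $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

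\begin{abstract}
For odd $p$, the primitivity of the Kolyvagin systems attached to modular forms is deduced from Eisenstein congruences. We show that for $p=2$ and non-solvable residual image, certain sums of Gross points and of Heegner points can be computed modulo $2$ from the Hecke module and its duality pairing. The Gross cycle is the characteristic vector of the pairing. The Kummer class of the Heegner cycle is the image of one universal cocycle of $\SL_2$. It follows, over any totally real field, that every semistable congruence class of odd multiplicity contains a form of analytic rank at most one. Over $\QQ$, under local hypotheses, we deduce a converse theorem from the residual Selmer group and a primitivity statement in the style of Kolyvagin's conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Kolyvagin system bounds a Selmer group, and the bound is sharp when the system is primitive. B\"uy\"ukboduk \cite{Buy} proved that the Kolyvagin systems over an unobstructed universal deformation ring form a free module of rank one, so that each Beilinson--Kato system is a multiple of a specialization of one generator. What is left of the main conjecture is that the multipliers are units. For odd $p$ the multipliers interpolate by Nakamura \cite{Nak}. They are units in many cases by \cite{SU,FW,CLW}, and W.~Zhang \cite{Zha} deduced the primitivity of Heegner points. These primitivity results all rest on Eisenstein congruences on a larger group.

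For $p=2$, converse theorems and the $2$-part of the Birch and Swinnerton-Dyer formula have recently been obtained for elliptic curves \cite{OA,BT}. There the residual image is contained in $S_3$. This article concerns non-solvable residual image, where we know of no earlier result of this kind. We show that the Hecke algebra itself can take the place of the Eisenstein series. Its pairing determines certain special cycles modulo $2$ (Theorem A), which gives a criterion for the non-vanishing of $L$-values (Theorem B). Its tangent space is bounded by the Selmer group of the \emph{standard} representation (Theorem C), and level raising then yields primitivity (Theorem D).

These results fall short of a main conjecture at $2$. Our identities hold only modulo $2$, and we do not prove an exact formula for the order of a Tate--Shafarevich group. The method says nothing for odd $p$.

\subsection{Hecke algebras as deformation rings}
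Let $F$ be a totally real field of degree $d$, and let $\Sigma$ and $\Sigma'$ be disjoint finite sets of finite places. Let $\Pi=\Pi(\Sigma,\Sigma')$ be the set of cuspidal automorphic representations $\pi$ of $\mathrm{PGL}_2(\Ad_F)$ of parallel weight $2$ such that
\begin{itemize}
\item $\pi_v$ is the Steinberg representation for $v\in\Sigma$;
\item $\pi_v$ is unramified, or is the unramified quadratic twist of the Steinberg representation, for $v\in\Sigma'$;
\item $\pi_v$ is unramified at all other finite places.
\end{itemize}
Every newform of parallel weight $2$, trivial character and squarefree level belongs to such a set. All members of $\Pi$ have the same root number $w=(-1)^{d+\#\Sigma}$.

Fix an isomorphism $\mathbb{C}\cong\overline{\QQ}_2$. Consider the $\ZZ_2$-algebra generated by the operators $T_v$ acting on $\Pi$, for $v\nmid2$ outside $\Sigma\cup\Sigma'$. Let $\TT$ be its localization at a maximal ideal $\mm$, let $k=\TT/\mm$, and let $\Pi_\mm\subset\Pi$ be the set of $\overline{\QQ}_2$-points of $\TT$. The \emph{multiplicity} of $\mm$ is
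\[
m=\dim_k\TT/2\TT .
\]
It is the number of members of $\Pi$ with a given residual system of eigenvalues belonging to $\mm$. Throughout the paper we assume:

\smallskip
\noindent(\textbf{H}) The residual representation $\rb:G_F\to\SL_2(k)$ has non-solvable image.
\smallskip

By Dickson's theorem the image is then all of $\SL_2(k)$, and $\#k\geq4$. By Carayol \cite{Car} there is a deformation $\rho:G_F\to\mathrm{GL}_2(\TT)$ of $\rb$, with cyclotomic determinant, whose traces generate $\TT$.

\subsection{The results}

\subsubsection{Special cycles}
Each member of $\Pi$ occurs exactly once on a quaternionic quotient $X$ of maximal level (\S\ref{sec:cycles}).

If $w=+1$, then $X$ is a finite set whose points $x$ have finite stabilizers $\Gamma_x$. Let $M$ be the $\mm$-part of the $\ZZ_2$-valued functions on $X$, with the pairing
\[
\langle\varphi,\psi\rangle=\sum_{x\in X}\frac{\varphi(x)\psi(x)}{\#\Gamma_x}.
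\]
The \emph{Gross cycle} $\theta\in M$ is the $\mm$-component of the function that counts the involutions in $\Gamma_x$.

If $w=-1$, then $X$ is a Shimura curve with Jacobian $J$. The \emph{Heegner cycle} $P\in(J(F)\otimes\ZZ_2)_\mm$ is the $\mm$-component of the canonical class of $X$.

Both cycles are combinations of torus orbits of CM points (Proposition \ref{prop:L}).

\begin{thma}[Theorem \ref{thm:main}]\hfill
\begin{itemize}
\item[(i)] If $w=+1$, the pairing on $M$ is $\ZZ_2$-valued and perfect, and
\[
\langle t\theta,\theta\rangle\equiv\Tr_{\TT/\ZZ_2}(t)\pmod 2\qquad\text{for all }t\in\TT .
\]
\item[(ii)] If $w=-1$, the Kummer class of $P$ in $H^1(F,J[2]_\mm)$ is the image of the cocycle
\[
\sigma\longmapsto(ab,cd),\qquad\text{where }\rho(\sigma)\equiv\begin{pmatrix}a&b\\c&d\end{pmatrix}\bmod 2,
\]
under an explicit map determined by the Weil pairing.
\end{itemize}
In either case the cycle is not divisible by $2$ if $m$ is odd.
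\end{thma}

\begin{thmb}[Theorem \ref{thm:nonvan}]
If $m$ is odd, then some $\pi\in\Pi_\mm$ satisfies $\mathrm{ord}_{s=1/2}L(s,\pi)\leq1$. If $m=1$, then every $\pi\in\Pi_\mm$ does.
\end{thmb}

Thus one unramified, non-congruence prime above $2$ with non-solvable image forces a semistable newform to have analytic rank at most one. There is no hypothesis on $F$ or on the restriction of $\rb$ to the places above $2$.

\begin{rem}
For elliptic curves over $\QQ$, the implication from odd modular degree to rank zero is the weak form of Watkins' conjecture. It was studied by Calegari and Emerton \cite{CE} and by Kazalicki and Kohen \cite{KK}. The latter compare a sum of squares of values of a quaternionic eigenform with the sum of its values modulo $2$, and Theorem A(i) develops that idea. Its proof also uses the Smith theory of Treumann and Venkatesh \cite{TV}. Theorem A(ii) uses the torsor of theta characteristics, as in Mumford \cite{Mum} and Poonen--Rains \cite{PR}. It has no counterpart for elliptic curves, since the cocycle above is a coboundary on $\SL_2(\FF_2)$.
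\end{rem}

\subsubsection{Selmer groups and primitivity}
Now let $F=\QQ$, and let $\rb:G_\QQ\to\SL_2(k)$ be surjective with $\#k\geq4$. We use the following hypotheses.

\smallskip
\noindent(\textbf{H1}) $\rb$ has Serre weight $2$, and $\rb|_{G_2}$ is a non-split extension of two distinct characters.

\noindent(\textbf{H2}) The conductor $N$ of $\rb$ is squarefree.

\noindent(\textbf{H3}) Complex conjugation has non-trivial image.
\smallskip

Under (\textbf{H2}), for each $\ell\mid N$ we have $\rb|_{G_\ell}\cong\left(\begin{smallmatrix}1&b_\ell\\0&1\end{smallmatrix}\right)$ with $b_\ell\in\mathrm{Hom}(G_\ell,k)$.

\smallskip
\noindent(\textbf{H4}) No non-zero $\eta\in\mathrm{Hom}(G_\QQ,k)$ that is unramified outside $N\infty$ satisfies $\eta|_{G_\ell}\in k\,b_\ell$ for all $\ell\mid N$.
\smallskip

For example, (\textbf{H4}) holds if $N$ is prime and $\rb(G_N)$ has order $4$. Let $r$ be the dimension of Greenberg's Selmer group of $\rb$ (Definition \ref{def:sel}).

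\begin{thmc}[Theorem \ref{thm:tangent}]
Assume \textup{(\textbf{H1})--(\textbf{H4})}. Then $r\geq1$. If $r=1$, every newform of weight $2$, trivial character and level $N$ that lifts $\rb$ has analytic rank at most one.
\end{thmc}

\begin{thmd}[Theorem \ref{thm:prim}]
Assume \textup{(\textbf{H1})--(\textbf{H4})}. There is a set $Q$ of $r-1$ primes with the following property. For every decomposition $\Sigma\sqcup\Sigma'=\{\ell\mid N\}\cup Q$ with $Q\subset\Sigma$, the representation $\rb$ occurs in $\Pi(\Sigma,\Sigma')$ with multiplicity one, and the corresponding Gross or Heegner cycle is non-zero modulo $\mm$. If $r>1$, there are infinitely many such $Q$.
\end{thmd}

\begin{rem}
The link between the adjoint and the standard representation in characteristic $2$ was used by Dummigan \cite{Dum} to produce deformations from Selmer classes of elliptic curves. We use it in the opposite direction. The induction in Theorem D follows \cite{Zha} and, at $2$, Le Hung and Li \cite{LL}. The new point is its base case, where Theorem A replaces the theorem of Skinner and Urban.
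\end{rem}

\subsection{Notations}
We write $G_v$ for a decomposition group at $v$. Set $A=\TT/2\TT$ and $V=k^2$. For an $\FF_2$-algebra $R$ and $g\in\SL_2(R)$, let $g^{(2)}$ be the matrix obtained by squaring each entry of $g$. Let $V_R^{(2)}$ be $R^2$ with $g$ acting through $g^{(2)}$, and put $V^{(2)}=V_k^{(2)}$. Squaring the coordinates gives a semilinear equivariant bijection $V\to V^{(2)}$.

\section{Local conditions and Selmer groups}

\subsection{A universal cocycle}
For an $\FF_2$-algebra $R$, define $\cc:\SL_2(R)\to V_R^{(2)}$ by
\[
\cc\begin{pmatrix}a&b\\c&d\end{pmatrix}=(ab,cd).
\]
The identity
\[
(aa'+bc')(ab'+bd')=a^2\,a'b'+b^2\,c'd'+ab\,(a'd'+b'c'),
\]
together with the same identity for the second row, shows that $\cc(gg')=g^{(2)}\cc(g')+\cc(g)$.

\begin{lemma}\label{lem:c}
For $\#k\geq4$, the class of $\cc$ is a basis of $H^1(\SL_2(k),V^{(2)})$.
\end{lemma}

\begin{proof}
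The cocycle vanishes on the diagonal torus, which fixes no non-zero vector. If $\cc$ were a coboundary it would therefore vanish identically, and it does not. The space $H^1(\SL_2(k),V)$ has dimension one by \cite{CPS}.
\end{proof}

\subsection{Kolyvagin primes}
In this subsection $F=\QQ$ and (\textbf{H1})--(\textbf{H3}) hold. A \emph{Kolyvagin prime} is a prime $q\nmid2N$ such that $\rb(\mathrm{Fr}_q)$ has order $2$. Let $Q$ be a finite set of Kolyvagin primes, and put $S_Q=\{\ell\mid2N\}\cup Q$. For each $\ell\in S_Q$ there is a unique $G_\ell$-stable line $V_\ell^+\subset V$.

\begin{define}\label{def:sel}
Let $\Sel_Q\subset H^1(\QQ,V)$ be the space of classes that are unramified at the primes outside $S_Q$, and that lie in the image $L_\ell$ of $H^1(\QQ_\ell,V_\ell^+)\to H^1(\QQ_\ell,V)$ for each $\ell\in S_Q$. Define $\Sel_Q^{(2)}\subset H^1(\QQ,V^{(2)})$ in the same way. The two spaces have the same dimension. Put $r=\dim_k\Sel_\emptyset$.
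\end{define}

\begin{lemma}\label{lem:cinsel}
The inflation of $\cc$ is a non-zero element of $\Sel_Q^{(2)}$.
\end{lemma}

\begin{proof}
It is non-zero by Lemma \ref{lem:c}, and it is unramified wherever $\rb$ is. On upper triangular matrices, $\cc$ takes values in the stable line. Inner automorphisms act trivially on cohomology, so the class of $\cc$ comes from the stable line on every Borel subgroup.
\end{proof}

\begin{prop}\label{prop:kill}
If $\dim\Sel_Q\geq2$, there are infinitely many Kolyvagin primes $q$ such that $\dim\Sel_{Q\cup\{q\}}=\dim\Sel_Q-1$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:c}, some $s\in\Sel_Q$ has non-zero restriction to $\ker\rb$. Then $s(\ker\rb)=V$, because $\SL_2(k)$ is transitive on non-zero vectors. Fix an involution $u\in\SL_2(k)$. There is $\sigma\in G_\QQ$ with $\rb(\sigma)=u$ and $s(\sigma)\notin(u-1)V$. By Chebotarev's theorem, there are infinitely many Kolyvagin primes $q$ for which $s_q$ spans the line $H^1_{\rm ur}(\QQ_q,V)=V/(u-1)V$.

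For such $q$ we have $L_q\cap H^1_{\rm ur}(\QQ_q,V)=0$. Indeed, a class in the intersection comes from an unramified homomorphism to $V_q^+=(u-1)V$, and so it is a coboundary in $V$.

The determinant makes $V$ self-dual. All our local conditions are isotropic for the Tate pairing, and $H^1(\mathbb{R},V)=0$ by (\textbf{H3}). Let $s'\in\Sel_{Q\cup\{q\}}$. Global reciprocity shows that $s'_q$ is orthogonal to $s_q$. Hence $s'_q$ is unramified, and therefore zero. So $\Sel_{Q\cup\{q\}}$ is the kernel of localization at $q$ on $\Sel_Q$, which has codimension one.
\end{proof}

\section{Characteristic vectors and special cycles}

\subsection{Symmetric forms in characteristic $2$}
Let $\Mb$ be a finite $A$-module, and let $B:\Mb\times\Mb\to\FF_2$ be a perfect symmetric pairing for which every element of $A$ is self-adjoint. For $t\in A$ the function $x\mapsto B(tx,x)$ is additive. So there is a unique $Z(t)\in\Mb$ with
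\[
B(tx,x)=B(x,Z(t))\qquad\text{for all }x\in\Mb .
\]
The map $Z:A\to\Mb$ is additive and satisfies $Z(s^2t)=sZ(t)$. Consequently
\[
Z\oplus Z:V_A^{(2)}\longrightarrow A^2\otimes_A\Mb
\]
is $\SL_2(A)$-equivariant. We call $z=Z(1)$ the \emph{characteristic vector} of $B$.

\begin{lemma}\label{lem:trace}
For every $t\in A$ we have $B(tz,z)=\Tr_{\FF_2}(t\mid\Mb)$. In particular, $z\neq0$ if $\dim_k\Mb$ is odd.
\end{lemma}

\begin{proof}
Let $(e_i)$ be an $\FF_2$-basis, with dual basis $e_i^*=\sum_jg_{ij}e_j$. The matrix $g_{ij}=B(e_i^*,e_j^*)$ is symmetric. Since $B(e_i^*,z)=g_{ii}$, we have $z=\sum_ig_{ii}e_i$. Off-diagonal terms cancel in pairs, so
\[
\Tr(t\mid\Mb)=\sum_{i,j}g_{ij}B(te_i,e_j)=\sum_ig_{ii}B(te_i,e_i)=B(tz,z).
\]
For the last assertion, take $t\in k\subset A$ with $\Tr_{k/\FF_2}(t)=1$.
\end{proof}

\subsection{The cycles}\label{sec:cycles}
Let $\mathbb{B}$ be the quaternion algebra over $\Ad_F$ ramified exactly at $\Sigma$ and at the infinite places. Put $G=\mathbb{B}_f^\times/\Ad_{F,f}^\times$. Let $K=\prod K_v\subset G$ be the compact open subgroup in which $K_v$ is the whole local group for $v\in\Sigma$, the normalizer of an Iwahori subgroup for $v\in\Sigma'$, and $\mathrm{PGL}_2(\mathcal{O}_v)$ otherwise. The members of $\Pi$ are the representations of parallel weight $2$ whose Jacquet--Langlands transfer to $G$ has $K$-fixed vectors. The fixed space is then a line.

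Suppose that $w=+1$. Then $\mathbb{B}$ comes from a totally definite algebra $D$ over $F$. Put $\Gamma=D^\times/F^\times$ and $X=\Gamma\backslash G/K$, and let $\Gamma_x=\Gamma\cap hKh^{-1}$ for $x=[h]$. This defines $M$ and $\theta$ as in the introduction. The module $M[1/2]$ is free of rank one over $\TT[1/2]$.

Suppose that $w=-1$. Let $X/F$ be the smooth projective coarse Shimura curve of level $K$, which need not be geometrically connected. Let $J=\mathrm{Pic}^0(X)$, and let $K_X$ be the canonical class. Since $\SL_2(k)$ is perfect, we can choose an odd, narrowly principal prime $v\notin\Sigma\cup\Sigma'$ with $T_v\notin\mm$. The operator $t_0=T_v-\mathrm{N}v-1$ is a unit of $\TT$, and it maps $\mathrm{Pic}(X_{\overline F})$ into $J(\overline F)$. We set
\[
P=t_0^{-1}\,(t_0K_X)_\mm\in(J(F)\otimes\ZZ_2)_\mm .
\]

\begin{prop}\label{prop:L}
Let $\pi\in\Pi_\mm$. If $\theta$ has a non-zero $\pi$-component, then $L(1/2,\pi)\neq0$. If $P$ has a non-zero $\pi$-component, then $L'(1/2,\pi)\neq0$.
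\end{prop}

\begin{proof}
We use the following consequences of Waldspurger's formula \cite{Wal} and of the Gross--Zagier formula \cite[Theorem 1.2]{YZZ}. Let $E/F$ be a CM quadratic extension embedded in $\mathbb{B}$.
\begin{itemize}
\item If $w=+1$ and $L(1/2,\pi_E)=0$, then all periods of the transfer of $\pi$ over $E^\times\backslash\Ad_E^\times/\Ad_F^\times$ vanish.
\item If $w=-1$ and $L'(1/2,\pi_E)=0$, then the sum over the $G_E$-orbit of any point with CM by $E$, projected to $J\otimes\QQ$ by means of the Hodge class, has zero $\pi$-component.
\end{itemize}
Recall also that $L(s,\pi_E)/L(s,\pi)$ is entire.

Let $w=+1$, let $\varphi$ be the $K$-fixed vector attached to $\pi$, and give $K$ volume one. Then
\[
\langle\varphi,\theta\rangle=\int_{\Gamma\backslash G}\varphi(h)\sum_\gamma\mathbf{1}_K(h^{-1}\gamma h)\,dh,
\]
where $\gamma$ runs over the involutions of $\Gamma$. Only finitely many conjugacy classes contribute. For each $\gamma$, the field $E=F(\gamma)$ is a CM field, and the centralizer of $\gamma$ contains $E^\times/F^\times$ with index $2$. The function $h\mapsto\mathbf{1}_K(h^{-1}\gamma h)$ is left invariant under $\Ad_{E,f}^\times$. Unfolding therefore expresses the contribution of the class of $\gamma$ as a combination of toric periods of translates of $\varphi$. These vanish if $L(1/2,\pi)=0$.

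Let $w=-1$. The Hodge class
\[
\mathcal{L}=K_X+\sum_x(1-1/e_x)[x]+(\text{cusps})\in\mathrm{Pic}(X)\otimes\QQ,
\]
where $x$ runs over the elliptic points and $e_x$ is the order of $x$, is compatible with pullback. Hence $t_0\mathcal{L}=0$. Cusps occur only for modular curves, and they contribute torsion by the Manin--Drinfeld theorem. So in $J(F)\otimes\QQ$ we have
\[
t_0K_X=-t_0\sum_x(1-1/e_x)[x].
\]
Elliptic points are CM points, and $e_x$ is constant on Galois orbits. Thus the right side has zero $\pi$-component if $L'(1/2,\pi)=0$.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}\hfill
\begin{itemize}
\item[(i)] Let $w=+1$. The pairing $\langle\,,\rangle$ on $M$ is $\ZZ_2$-valued and perfect. The image of $\theta$ in $\Mb=M/2M$ is the characteristic vector $z$ of the reduced pairing.
\item[(ii)] Let $w=-1$. For a suitable basis of $\rho\bmod2$ there are a pair $(\Mb,B)$ as above, with $\dim_k\Mb=m$, and an isomorphism $J[2]_\mm\cong A^2\otimes_A\Mb$ of $A[G_F]$-modules, under which the Kummer class of $P$ is
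\[
\delta(P)=(Z\oplus Z)_*\,[\cc\circ\rho].
\]
Every element of $A$ that annihilates $\delta(P)$ annihilates $z$.
\end{itemize}
\end{thm}

The proof is given in Section \ref{sec:proof}. Together with Lemma \ref{lem:trace}, the theorem implies Theorem A.

\section{Applications}

\subsection{Non-vanishing of $L$-values}

\begin{thm}\label{thm:nonvan}
The number of $\pi\in\Pi_\mm$ with $\mathrm{ord}_{s=1/2}L(s,\pi)\leq1$ is at least $\dim_{\FF_2}Az$. If $m$ is odd, it is at least $[k:\FF_2]$.
\end{thm}

\begin{proof}
Let $y$ be $\theta$ or $P$, according to the sign. The module $\TT y$ is $\ZZ_2$-free. For $y=P$ this holds because $\rb$ is irreducible, so that $J[2]_\mm$ has no Galois invariants. The rank of $\TT y$ is the number of $\pi$ at which $y$ has a non-zero component.

By Theorem \ref{thm:main}, $\TT y/2\TT y$ surjects onto $Az$. The first assertion now follows from Proposition \ref{prop:L}. If $m$ is odd, then $Az$ is a non-zero $k$-vector space by Lemma \ref{lem:trace}.
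\end{proof}

Since $\#\Pi_\mm=m\,[k:\FF_2]$, this proves Theorem B.

\begin{cor}
Suppose that $\Mb$ is free of rank one over $A$, and identify it with $A$. Then $z^2$ generates the socle of $A$ if $m$ is odd, and $z^2=0$ if $m$ is even. In particular:
\begin{itemize}
\item[(i)] $z$ generates $\Mb$ if and only if $m=1$;
\item[(ii)] if $A\cong k[x]/(x^m)$ with $m$ odd, then more than half of the members of $\Pi_\mm$ have analytic rank at most one.
\end{itemize}
\end{cor}

\begin{proof}
Write $B(s,t)=\lambda(st)$. Lemma \ref{lem:trace} gives $\lambda(tz^2)=m\,\Tr_{k/\FF_2}(t\bmod\mm)$ for all $t\in A$. Since $B$ is perfect, this proves the assertion about $z^2$, and (i) follows. In (ii), $z$ is a unit multiple of $x^{(m-1)/2}$, so $\dim_kAz=(m+1)/2$.
\end{proof}

\subsection{The Selmer group controls the Hecke algebra}
For the rest of this section, $F=\QQ$ and (\textbf{H1})--(\textbf{H4}) hold.

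\begin{thm}\label{thm:tangent}
Let $Q$ be a finite set of Kolyvagin primes, and let $\Sigma\sqcup\Sigma'=\{\ell\mid N\}\cup Q$ with $Q\subset\Sigma$. Suppose that $\rb$ occurs in $\Pi(\Sigma,\Sigma')$. Then
\[
\dim_k\mm/(\mm^2,2)\leq\dim_k\Sel_Q-1 .
\]
In particular, $m=1$ if $\dim\Sel_Q=1$.
\end{thm}

\begin{proof}
\emph{Step 1: local structure of $\rho$.} We show that for each $\ell\in S_Q$, the module $\TT^2$ has a $G_\ell$-stable free direct summand of rank one. Since $\TT$ is reduced and torsion-free, identities in $\TT$ may be checked on each specialization $\rho_\pi$.

Let $\ell\in\Sigma\cup\Sigma'$. Every $\pi\in\Pi_\mm$ is special at $\ell$; for $\ell\in\Sigma'$ this holds because $\rb$ is ramified there. So $\rho_\pi|_{G_\ell}$ is an extension of $\gamma$ by $\gamma\chi_{\rm cyc}$, where $\gamma^2=1$ and $\gamma$ does not depend on $\pi$. Choose $\sigma\in G_\ell$ with $\rb(\sigma)\neq1$. The matrix $\rho(\sigma)-\gamma(\sigma)$ has determinant zero and is non-zero modulo $\mm$, so its image is a free direct summand of rank one. The group $G_\ell$ acts on this summand by $\gamma\chi_{\rm cyc}$, hence trivially modulo $2$.

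Let $\ell=2$. Every $\pi\in\Pi_\mm$ is ordinary at $2$, since $\rb|_{G_2}$ would otherwise be irreducible. Choose $\sigma\in G_2$ such that $\rb(\sigma)$ has distinct eigenvalues, and diagonalize $\rho(\sigma)$ over $\TT$. The ordinary line of $\rho_\pi$ is an eigenline of $\sigma$ that reduces to $V_2^+$. So one eigenline of $\rho(\sigma)$ is $G_2$-stable. Modulo $2$, inertia acts trivially on this line and on the quotient.

\emph{Step 2: the map to the Selmer group.} Let $x:A\to k[\epsilon]$ be a tangent vector. Write $\rho_x=(1+\epsilon\xi)\rb$ with $\xi\in Z^1(G_\QQ,\mathfrak{sl}_2)$. There is an exact sequence of $\SL_2(k)$-modules
\[
0\longrightarrow k\longrightarrow\mathfrak{sl}_2\stackrel{\rm pr}{\longrightarrow}V^{(2)}\longrightarrow0,
\qquad{\rm pr}\begin{pmatrix}a&b\\c&a\end{pmatrix}=(b,c).
\]
By Step 1, for $\ell\in S_Q$ the restriction $\xi|_{G_\ell}$ is cohomologous to a cocycle whose values preserve $V_\ell^+$. Hence $[{\rm pr}\,\xi]\in\Sel_Q^{(2)}$. By Lemma \ref{lem:cinsel}, it suffices to show that the linear map
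\[
x\longmapsto[{\rm pr}\,\xi]\in\Sel_Q^{(2)}/k\cc
\]
is injective.

\emph{Step 3: injectivity.} Conjugation of $\rho_x$ by $1+\epsilon Y$ with $Y\in\mathfrak{sl}_2$ changes ${\rm pr}\,\xi$ by an arbitrary coboundary. Conjugation by $1+\epsilon\,\mathrm{diag}(s,0)$ changes it by $s\cc$, because
\[
g\begin{pmatrix}1&0\\0&0\end{pmatrix}g^{-1}=\begin{pmatrix}ad&ab\\cd&bc\end{pmatrix}
\qquad\text{for }g=\begin{pmatrix}a&b\\c&d\end{pmatrix}.
\]
So if $x$ is in the kernel, then $\rho_x\cong(1+\epsilon\eta)\rb$ for some $\eta\in\mathrm{Hom}(G_\QQ,k)$ unramified outside $S_Q$ and $\infty$.

The stable line of $\rho_x$ at $2$ is an eigenline of the element chosen in Step 1, so it is $V_2^+\otimes k[\epsilon]$. Inertia acts trivially on it, and thus $\eta$ is unramified at $2$.

For $\ell\in\Sigma\cup\Sigma'$, write $\rb|_{G_\ell}=\left(\begin{smallmatrix}1&b_\ell\\0&1\end{smallmatrix}\right)$. By Step 1, $\rho_x(G_\ell)$ fixes a vector $(1,\epsilon s)$, which means that $\eta|_{G_\ell}=sb_\ell$. For $\ell\in Q$ this says that $\eta$ is unramified at $\ell$. So $\eta=0$ by (\textbf{H4}). Since $A$ is generated by traces, $x$ is the zero tangent vector.
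\end{proof}

Theorem C follows from the case $Q=\emptyset$, Lemma \ref{lem:cinsel} and Theorem B.

\subsection{Primitivity}
We need the existence of lifts with prescribed local behaviour. For every finite set $Q$ of Kolyvagin primes, and every choice of unramified characters $\gamma_\ell$ with $\gamma_\ell^2=1$, the representation $\rb$ has a $2$-adic lift with cyclotomic determinant that is
\begin{itemize}
\item Barsotti--Tate at $2$;
\item an extension of $\gamma_\ell$ by $\gamma_\ell\chi_{\rm cyc}$ at each odd $\ell\in S_Q$;
\item unramified at all other primes.
\end{itemize}
This is due to Khare and Wintenberger \cite[Part II, Proposition 4.5, Corollary 4.7 and Theorem 10.1]{KW}, and uses (\textbf{H}). The lift is modular by \cite{KW,Kis}. By the Ramanujan bound, the corresponding newform is special at each odd $\ell\in S_Q$.

\begin{thm}\label{thm:prim}
There is a set $Q$ of $r-1$ Kolyvagin primes with $\dim\Sel_Q=1$, and there are infinitely many if $r>1$. For any such $Q$, and any $\Sigma,\Sigma'$ as in Theorem \ref{thm:tangent}, the representation $\rb$ occurs in $\Pi(\Sigma,\Sigma')$ and $\TT=W(k)$. The cycle $\theta$ or $P$ is non-zero modulo $\mm$, and every $\pi\in\Pi_\mm$ has analytic rank at most one.
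\end{thm}

\begin{proof}
Apply Proposition \ref{prop:kill} a total of $r-1$ times to obtain $Q$. The lifting theorem above, with $\gamma_\ell$ trivial exactly for $\ell\in\Sigma$, shows that $\rb$ occurs. Theorem \ref{thm:tangent} gives $m=1$, so $\TT=W(k)$ and $\mm=2\TT$. The remaining assertions follow from Theorems A and B.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Gross points}
Assume that $w=+1$. Choose an auxiliary odd place outside $\Sigma\cup\Sigma'$. Let $K'\subset K$ be obtained by replacing the component of $K$ there with a torsion-free principal congruence subgroup. Put
\[
\Delta=K/K',\qquad X'=\Gamma\backslash G/K'.
\]
The groups $\Gamma\cap hK'h^{-1}$ are finite and torsion-free, hence trivial. So the stabilizer in $\Delta$ of a point of $X'$ above $x$ is isomorphic to $\Gamma_x$.

Let $\ZZ_2[X']$ be the module of functions on $X'$, with the pairing $(\varphi,\psi)=\sum_{x'}\varphi(x')\psi(x')$. Omitting the Hecke operator at the auxiliary place changes neither $\TT$ nor $M$, by Chebotarev's theorem. The remaining operators are self-adjoint, so $M'=\ZZ_2[X']_\mm$ is an orthogonal direct summand. We have $M=(M')^\Delta$, and $\langle\,,\rangle=(\#\Delta)^{-1}(\,,)$ on $M$.

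\begin{lemma}\label{lem:proj}
The $\ZZ_2[\Delta]$-module $M'$ is projective.
\end{lemma}

\begin{proof}
Let $g\in\Delta$ be an involution. Restriction to the fixed set identifies the Tate group $\widehat H^0(\langle g\rangle,\ZZ_2[X'])$ with the $\FF_2$-valued functions on $(X')^g$. For $[h]\in(X')^g$, there is a unique involution $\gamma\in\Gamma$ such that $\gamma h=h\kappa$ with $\kappa\in K$ lifting $g$. We partition $(X')^g$ into finitely many sets $Y_E$ according to the isomorphism class of $E=F(\gamma)$.

Let $\varphi$ be $g$-invariant, and let $v$ be a place at which $T_v$ is defined. The value $(T_v\varphi)(h)$ is a sum over the neighbours of the base vertex in the tree at $v$. The involution $\kappa_v$ permutes these neighbours and preserves the summands. Modulo $2$, only the fixed neighbours contribute. They give points of $(X')^g$ with the same $\gamma$. So the decomposition according to the sets $Y_E$ is Hecke stable.

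The element $\kappa_v$ is represented by a matrix of trace zero in $\mathrm{GL}_2(\mathcal{O}_v)$ that generates $E_v$. If $v$ is inert in $E$, its characteristic polynomial is irreducible modulo $v$, and no neighbour is fixed. Thus $T_v$ annihilates the functions on $Y_E$.

By (\textbf{H}) we have $\rb(G_E)=\SL_2(k)$. Hence there is a place $v$ inert in $E$ with $T_v\notin\mm$. It follows that $\widehat H^0(\langle g\rangle,M')=0$.

Let $U\subset\Delta$ be a Sylow $2$-subgroup. As a $\ZZ_2[U]$-module, $M'$ is a summand of a permutation module. The modules $\ZZ_2[U/U']$ are indecomposable, so by the Krull--Schmidt theorem $M'$ is a direct sum of such modules. If some $U'$ were non-trivial, an involution in $U'$ would have non-zero $\widehat H^0$ on $M'$. So $M'$ is free over $\ZZ_2[U]$, and therefore projective over $\ZZ_2[\Delta]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\textup{(i)}]
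By Lemma \ref{lem:proj}, the norm $\nu=\sum_{g\in\Delta}g$ induces an isomorphism from the coinvariants $M'_\Delta$ onto $M$. For $\varphi\in M'$ and $\psi\in M$ we have $\langle\nu\varphi,\psi\rangle=(\varphi,\psi)$. The right side pairs $M'_\Delta$ perfectly with $(M')^\Delta$. So $\langle\,,\rangle$ is $\ZZ_2$-valued and perfect.

Since $(\varphi,g\varphi)=(\varphi,g^{-1}\varphi)$, we have modulo $2$
\[
\langle\nu\varphi,\nu\varphi\rangle
=\sum_{g\in\Delta}(\varphi,g\varphi)
\equiv\sum_{g^2=1}(\varphi,g\varphi)
\equiv\sum_{g^2=1}\ \sum_{x'\in(X')^g}\varphi(x').
\]
In the last step, the points moved by $g$ cancel in pairs, and $\varphi(x')^2\equiv\varphi(x')$.

The term $g=1$ is the pairing of $\varphi$ with the constant function, which has zero $\mm$-component. The other terms count the involutions in the stabilizer of each point, so their sum is $(\varphi,\theta)=\langle\nu\varphi,\theta\rangle$. As $\nu\varphi$ runs over all of $M$, the image of $\theta$ is the characteristic vector.
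\end{proof}

\subsection{Heegner points}
Assume that $w=-1$. Let $L$ be the $\mm$-part of the $2$-adic Tate module of $J$. By the Eichler--Shimura relation and multiplicity one, $L[1/2]\cong\rho[1/2]$. Hence $\TT[G_F]$ acts on $L$ through its image under $\rho$, which is $\mathrm{M}_2(\TT)$ by (\textbf{H}) and Nakayama's lemma. Any basis of $\rho\bmod2$ therefore gives a decomposition
\[
H:=J[2]_\mm=A^2\otimes_A\Mb=\Mb\oplus\Mb,\qquad\dim_k\Mb=m .
\]

We choose the basis as follows. Take $\sigma_0\in G_F$ such that $\rb(\sigma_0)$ has distinct eigenvalues in $k$, and diagonalize $\rho(\sigma_0)$ over $A$. Then $\rho(\sigma_0)-1$ is invertible. Since $\rb$ is surjective, there is $\sigma_1\in G_F$ for which both entries in the first row of $\rho(\sigma_1)$ are units. After rescaling one basis vector, their product is $1$. Thus
\begin{equation}\label{eq:basis}
\cc(\rho(\sigma_0))=(0,0),\qquad\cc(\rho(\sigma_1))=(1,*).
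\end{equation}

\begin{lemma}\label{lem:weil}
There is a perfect symmetric pairing $B$ on $\Mb$, for which $A$ is self-adjoint, such that the Weil pairing on $H$ is
\[
e\bigl((x,y),(x',y')\bigr)=B(x,y')+B(y,x').
\]
\end{lemma}

\begin{proof}
The Hecke operators are self-adjoint, so $H$ is an orthogonal summand of $J[2]$. The adjoint of $\rho(\sigma)$ on $H$ is its inverse, which is its adjugate. By linearity, the adjoint of every element of $\mathrm{M}_2(A)$ is its adjugate. The two diagonal idempotents are then adjoint to each other, so both copies of $\Mb$ are isotropic. Put $B(x,y)=e((x,0),(0,y))$. This pairing is perfect. It is symmetric because $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)\in\SL_2(A)$ preserves $e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\textup{(ii)}]
Choose $\vartheta\in\mathrm{Pic}(X_{\overline F})$ with $2\vartheta=K_X$. Then $t_0\vartheta\in J(\overline F)$ is a half of $t_0K_X$. So $\delta(P)$ is the class of the $\mm$-component of the cocycle $\sigma\mapsto\sigma\vartheta-\vartheta$.

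By Mumford \cite{Mum}, the function
\[
q_\vartheta(u)=h^0(\vartheta+u)+h^0(\vartheta)\bmod2
\]
is a quadratic form on $J[2]$ with polarization $e$. It follows that
\[
\sigma q_\vartheta-q_\vartheta=q_{\sigma\vartheta}-q_\vartheta=e(\sigma\vartheta-\vartheta,\,\cdot\,).
\]
Two quadratic forms on $H$ with polarization $e$ differ by a linear form. We may therefore compute $\delta(P)$ from any one of them, and we use $q(x,y)=B(x,y)$.

Let $\rho(\sigma)\equiv\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\bmod2$. Then
\begin{align*}
(\sigma q-q)(x,y)&=B(dx+by,\,cx+ay)-B(x,y)\\
&=B(cd\,x,x)+B(ab\,y,y)\\
&=e\bigl((Z(ab),Z(cd)),(x,y)\bigr),
\end{align*}
where we used $ad+bc=1$. This proves the formula for $\delta(P)$.

Finally, suppose that $t\,\delta(P)=0$ for some $t\in A$. Then there is $n\in H$ with
\[
t\,(Z\oplus Z)\bigl(\cc(\rho(\sigma))\bigr)=(\rho(\sigma)-1)\,n\qquad\text{for all }\sigma\in G_F .
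\]
By \eqref{eq:basis}, taking $\sigma=\sigma_0$ gives $n=0$. Taking $\sigma=\sigma_1$ then gives $tz=tZ(1)=0$.
\end{proof}

\end{document}
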